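\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Gr}{\on{Gr}}
\nc{\Fl}{\on{Fl}}
\nc{\Iw}{\on{I}}
\nc{\IC}{\on{IC}}
\nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}}
\nc{\Rep}{\on{Rep}}
\nc{\Coh}{\on{Coh}}
\nc{\Hecke}{\on{Hecke}}
\nc{\Pv}{\on{P}}
\nc{\EE}{{\mathbb E}}
\nc{\CC}{{\mathbb C}}
\nc{\DD}{{\mathbb D}}
\nc{\Gm}{{\mathbb G}_m}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\OO}{{\mathcal O}}
\nc{\hO}{\widehat{\mathcal O}}
\nc{\hK}{\widehat{\mathcal K}}
\nc{\T}{{\mathcal T}}
\nc{\F}{{\mathcal F}}
\nc{\E}{{\mathcal E}}
\nc{\X}{{\mathcal X}}
\nc{\cS}{{\mathcal S}}
\nc{\bO}{{\mathbf O}}
\nc{\cG}{{\check G}}
\nc{\cg}{{\check{\mathfrak g}}}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}

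\title[Central sheaves acting on arbitrary perverse sheaves]
{The action of spherical and central sheaves \\ on arbitrary perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\ssec{Overview}

Let $G$ be an adjoint semisimple group with affine Grassmannian $\Gr$, affine flag variety $\Fl$ and Langlands dual group $\cG$. In \cite{Ga} Gaitsgory attached to each $V\in\Rep(\cG)$ a central perverse sheaf $Z(V)$ on $\Fl$, together with a nilpotent monodromy endomorphism $M_V$. He proved that $\T\star Z(V)$ is perverse for {\it every} perverse sheaf $\T$ on $\Fl$, and that spherical sheaves have the same property on $\Gr$. So $\Rep(\cG)$ acts on the abelian categories $\Pv(\Gr)$ and $\Pv(\Fl)$ of all perverse sheaves. This is the geometric form of the action of the Bernstein center on the universal unramified and Iwahori--spherical representations of a $p$--adic group.

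These actions are by now well understood on sheaves which are constant along Iwahori orbits, where simple objects are labelled by the affine Weyl group. A general simple perverse sheaf, however, has arbitrary support and arbitrary, possibly wild, monodromy. The purpose of this paper is to describe how $\Rep(\cG)$ acts on such a sheaf.

\medskip

On $\Gr$ the answer is a Steinberg tensor product theorem. {\it Every simple perverse sheaf on $\Gr$ is uniquely of the form $\T\star\IC_\lambda$, where $\T$ is a simple sheaf whose convolution with every simple spherical sheaf is simple.} These ``restricted'' sheaves $\T$ are in bijection with the simple perverse sheaves on the arc space of the flag variety. The theorem holds in every characteristic, with modular coefficients as well, and for holonomic D--modules.

As a consequence we classify the simple Hecke eigensheaves on $\Gr$, that is, the simple objects of the category which local geometric Langlands duality assigns to an unramified local system. We also show that finitely generated eigensheaves have finite length. This is a strong form of Conjecture 1.3.7 of \cite{ABBGM}.

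\medskip

On $\Fl$ the monodromy intervenes. Consider a simple $\Ql$--perverse sheaf $\T$ on $\Fl$ defined over a finite field. We attach to it a parameter of Deligne--Langlands type: a nilpotent element $e\in\cg$, a subgroup $H$ {\it of finite index} in the centralizer of $e$, and an irreducible projective representation $\tau$ of $H$. Modulo sheaves belonging to smaller nilpotent orbits, $\T\star Z(V)$ is the representation $\tau\otimes V$, and $M_V$ is the action of $e$. Thus the representation--theoretic meaning of the monodromy, anticipated in \cite{Ga} and found for Iwahori--equivariant sheaves in \cite{B1,BO}, does not depend on any equivariance.

\medskip

The two proofs are independent. On $\Gr$ we show that an unexpected quotient of $\T\star\IC_\lambda$ forces $\T$ to be constant along a family of Mirkovi\'c--Vilonen cycles, and hence to be equivariant for a larger group. No decomposition theorem is used. On $\Fl$ we combine a finiteness theorem with Gabber's theorem on the monodromy filtration.

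\ssec{Conventions}\label{conv}

The ground field $k$ is algebraically closed, $\hO=k[[t]]$, $\hK=k((t))$ and $K=G(\hO)$. We fix opposite Borel subgroups $B=TN$ and $B^-=TN^-$, with root subgroups $u_\alpha:{\mathbb G}_a\to G$. The simple roots are $\alpha_i$, and $u_i=u_{\alpha_i}$. The fundamental coweights are $\omega_i$, and $\Lambda^+$ is the set of dominant coweights. We put $d_\lambda=\langle2\rho,\lambda\rangle$ and $\lambda^*=-w_0\lambda$. The embedding of the orbit $\Gr^\lambda=K\cdot t^\lambda$ is denoted $j_\lambda$, and $S_\eta=N(\hK)\cdot t^\eta$.

Sheaves have coefficients in an algebraically closed field $\EE$. On $\Gr$ we allow any of the following theories:
\begin{itemize}
\item \'etale sheaves, with $\EE=\Ql$ or $\ol{\mathbb F}_\ell$ and $\ell\neq\on{char}k$;
\item constructible sheaves in the classical topology, with $k=\CC$ and any $\EE$;
\item holonomic D--modules, with $k=\EE=\CC$.
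\end{itemize}
The group $\cG$ is taken over $\EE$. For $f$ smooth of relative dimension $d$ we write $f^\dagger=f^*[d]$. Two facts from \cite[4.2, 4.3]{BBD} will be used repeatedly:

\smallskip

\noindent(P1) If $f$ is smooth and surjective with connected fibers, then $f^\dagger$ is fully faithful on perverse sheaves and preserves simplicity.

\noindent(P2) Two simple perverse sheaves with isomorphic non--zero restrictions to an open subset are isomorphic.

\smallskip

A perverse sheaf on $K$ means a perverse sheaf on $G(\hO/t^n)$ for some $n$, different $n$ being compared by $\dagger$--pull-back. The same convention applies to the arc space $K/B^-(\hO)$ of the flag variety. In geometric arguments $K$ is tacitly replaced by $G(\hO/t^n)$ with $n$ large.

\ssec{Acknowledgments}

For sheaves constant along Iwahori orbits, Theorems \ref{st} and \ref{hecke} are due to Arkhipov, Bezrukavnikov, Braverman, Gaitsgory and Mirkovi\'c \cite{ABBGM}, and with modular coefficients to Achar and Riche \cite{AR1,AR2}. Our deduction of Theorem \ref{hecke} from Theorem \ref{st} follows their pattern. The relation between convolution fibers and Mirkovi\'c--Vilonen cycles is Anderson's \cite{An}. Lemma \ref{mv} is a geometric form of a property of the crystals of \cite{BG}.

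Theorem \ref{fl} is modelled on the description of Lusztig's cell categories by Bezrukavnikov \cite{B1} and Bezrukavnikov--Ostrik \cite{BO}, from which we borrow the Tannakian point of view. Its proof uses the equivalence of \cite{B3}, so it does not give a new proof of their results.

\section{Formulation of the results}

\ssec{The affine Grassmannian}

\sssec{}

Let $V\mapsto\cS_V$ be the Satake equivalence \cite{MV}. The simple module of highest weight $\lambda$ goes to $\IC_\lambda$, and the Weyl module goes to $\Delta_\lambda={}^pH^0(j_{\lambda!}\EE[d_\lambda])$. For $\T\in\Pv(\Gr)$ the convolution $\T\star V:=\T\star\cS_V$ is perverse, by \cite[Proposition 6]{Ga}; see \cite[Lemma 2.3]{BGMRR} for general coefficients. So $\Rep(\cG)$ acts on $\Pv(\Gr)$, exactly in both variables.

\sssec{}\label{defres}

For $\mu\in\Lambda^+$ let $K_\mu\subset K$ be the stabilizer of $t^\mu$. It is smooth and connected, and multiplication is an open embedding
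\begin{equation}\label{cell}
t^\mu N(\hO)t^{-\mu}\times B^-(\hO)\hookrightarrow K_\mu .
\end{equation}
Hence $K_{\mu+\lambda}\subset K_\mu$ for $\lambda\in\Lambda^+$, and we get a smooth surjection $q:\Gr^{\mu+\lambda}\to\Gr^\mu$ with connected fibers.

A simple perverse sheaf $\T$ on $\Gr$ has the form $j_{\mu!*}\F$ for a unique $\mu=\mu(\T)$ and a unique simple perverse sheaf $\F$ on $\Gr^\mu$. By (P1),
$$\T^\lambda:=(j_{\mu+\lambda})_{!*}\,q^\dagger\F$$
is again simple. We call a simple sheaf {\it restricted} if it is not of the form $\T^\lambda$ with $\lambda\neq0$.

Let $\wt\T$ be the $\dagger$--pull-back of $\F$ under the map $K\to\Gr^\mu$, $g\mapsto gt^\mu$. It is simple, and equivariant for right translations by $K_\mu\supset B^-(\hO)$. So it can be regarded as a sheaf on $K/B^-(\hO)$. It does not change when $\T$ is replaced by $\T^\lambda$.

\begin{thm}\label{st}\hfill

\smallskip
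\noindent{\rm(a)} If $\T$ is restricted, then $\T\star\IC_\lambda\simeq\T^\lambda$ for all $\lambda\in\Lambda^+$. In particular, this convolution is simple.

\smallskip
\noindent{\rm(b)} If $\T,\T'$ are restricted and $V,V'\in\Rep(\cG)$, then the natural map
$$\Hom(\T,\T')\otimes\Hom_\cG(V,V')\to\Hom(\T\star V,\T'\star V')$$
is bijective.

\smallskip
\noindent{\rm(c)} Every simple perverse sheaf on $\Gr$ is isomorphic to $\T\star\IC_\lambda$ for a unique restricted $\T$ and a unique $\lambda\in\Lambda^+$.

\smallskip
\noindent{\rm(d)} The assignment $\T\mapsto\wt\T$ is a bijection between isomorphism classes of restricted sheaves and of simple perverse sheaves on $K/B^-(\hO)$.
\end{thm}

Thus the Grothendieck group of $\Pv(\Gr)$ is a free module over the representation ring of $\cG$, with a basis formed by the restricted sheaves. If $\on{char}\EE=0$, it also follows that convolution with a spherical sheaf preserves semisimplicity, with no purity assumption.

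For example, let $G=PGL(2)$. Then $\Gr^n$ is the scheme of $\hO/t^n$--points of ${\mathbb P}^1$. For $n\geq1$ the sheaf $j_{n!*}\F$ is restricted unless $\F$ is pulled back from $\Gr^{n-1}$.

\ssec{Hecke eigensheaves}

\sssec{}

Let $R=\OO(\cG)$, regarded as an algebra in the ind--completion of $\Rep(\cG)$. The category $\Hecke(\Gr)$ of Hecke eigensheaves is the category of $R$--modules in the ind--completion of $\Pv(\Gr)$. An object is {\it finitely generated} if it is a quotient of $\X\star R$ for some $\X\in\Pv(\Gr)$.

\begin{thm}\label{hecke}
The objects $\T\star R$ with $\T$ restricted are simple and pairwise non--isomorphic, and they exhaust the simple objects of $\Hecke(\Gr)$. Every finitely generated object of $\Hecke(\Gr)$ has finite length.
\end{thm}

In particular, subobjects of finitely generated objects are finitely generated, which is the assertion of \cite[Conjecture 1.3.7]{ABBGM}.

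\smallskip

\noindent{\it Remark.} Nothing is lost here by taking $G$ adjoint. For any reductive group, restriction to the neutral component of $\Gr$ identifies $R$--modules with modules over $\OO(\cG/Z(\cG))$, and the latter category depends only on the adjoint group.

\sssec{}

Let $k=\CC$, and identify D--modules on $\Gr$ with critically twisted ones by means of the critical line bundle. Global sections of a D--module then form a module over the affine algebra $\widehat{\mathfrak g}_{crit}$. The center acts on it through the algebra ${\mathfrak z}$ of functions on regular opers. Fix a character $\chi:{\mathfrak z}\to\CC$ and put $\Gamma_\chi(\X)=\Gamma(\Gr,\X)\otimes_{\mathfrak z}\CC_\chi$.

\begin{cor}\label{km}
The $\widehat{\mathfrak g}_{crit}$--modules $\Gamma_\chi(\T)$ with $\T$ restricted are irreducible and pairwise non--isomorphic. For every holonomic $\X$, the module $\Gamma_\chi(\X)$ has a finite composition series with factors of this form.
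\end{cor}

\ssec{Affine flags}

\sssec{}\label{defsupp}

In this subsection $k=\ol{\mathbb F}_q$ and $\EE=\Ql$. Let $\Iw$ be the Iwahori subgroup, and let $\IC_w$ be the simple objects of $\Pv_{\Iw}(\Fl)$, indexed by the extended affine Weyl group.

By \cite[Theorems 1 and 2]{Ga} and Gaitsgory's appendix to \cite{B1}, the formula $\X\star V:=\X\star Z(V)$ defines an exact action of $\Rep(\cG)$ on $\Pv(\Fl)$, and $M_{V\otimes V'}=M_V\otimes1+1\otimes M_{V'}$. We ignore Tate twists. It follows (cf. Sect.~\ref{coh}) that $\OO(\cg)$ acts on the $R$--module $\X\star R$. The action is characterized by the property that on $(\X\star V)\star R\simeq(\X\star R)\otimes V$ the monodromy is the tautological element of $\OO(\cg)\otimes\End(V)$. Let $J(\X)\subset\OO(\cg)$ be the annihilator of $\X\star R$. We call its zero set the {\it spectral support} of $\X$.

For a nilpotent orbit $\bO\subset\cg$, let $\Pv_{\leq\bO}$ be the abelian category of those $\X\in\Pv(\Fl)$ for which $J(\X)$ contains the ideal of the variety $\ol\bO$. Let $\Pv_{<\bO}\subset\Pv_{\leq\bO}$ be the Serre subcategory of objects with spectral support in $\ol\bO\setminus\bO$. We put $\Pv_\bO=\Pv_{\leq\bO}/\Pv_{<\bO}$.

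\sssec{}

Let $\tau$ be a projective representation of an algebraic group $H$, and let $\wt H$ be the pull-back to $H$ of the extension $GL(\tau)\to PGL(\tau)$. We denote by $\Rep_\tau(H)$ the category of finite--dimensional representations of $\wt H$ on which the central $\Gm$ acts as it does on $\tau$.

\begin{thm}\label{fl}
Let $\T$ be a simple perverse sheaf on $\Fl$ defined over a finite field.

\smallskip
\noindent{\rm(a)} $J(\T)$ is the ideal of the closure of a single nilpotent orbit $\bO(\T)$. It is the smallest of the orbits $\bO(\IC_w)$, where $w$ runs over the elements such that $\T$ is a constituent of the perverse cohomology of $\T\star\IC_w$.

\smallskip
\noindent{\rm(b)} Let $e\in\bO(\T)$, with centralizer $\cG_e$. Let $\langle\T\rangle\subset\Pv_{\bO(\T)}$ be the full subcategory of subquotients of the objects $\T\star Z(V)$. There exist a subgroup $H\subset\cG_e$ of finite index and an irreducible projective representation $\tau$ of $H$, canonical up to conjugation, and an equivalence
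$$\langle\T\rangle\simeq\Rep_\tau(H).$$
It takes $\T$ to $\tau$, convolution with $Z(V)$ to tensor product with $V|_H$, and $M_V$ to the action of $e$ on $V$.
\end{thm}

The map $w\mapsto\bO(\IC_w)$ induces Lusztig's bijection between two--sided cells and nilpotent orbits (\cite{B2}, \cite[Sect.~11]{B3}). So (a) places $\T$ in a two--sided cell of the affine Weyl group. If $e=0$, then $H=\cG$ is simply connected and no quotient is taken, so (b) is again a Steinberg theorem. At the other extreme, take $G=PGL(2)$, $\T=\delta_1$ and $\dim V=2$. Then $e$ is regular, and of the three--step filtration of $Z(V)$ described in \cite{Ga} only the two $\delta$--functions survive in $\Pv_{\bO(\T)}$. They form the Jordan block of $e$ on $V$.

\smallskip

\noindent{\it Remark.} The finite field of definition is used only in Lemma \ref{gabber}. We do not know whether Theorem \ref{fl}(b) holds with modular coefficients, and we do not determine which pairs $(H,\tau)$ occur.

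\section{Proofs-I}

\ssec{Two lemmas}

\sssec{}

Theorem \ref{st} will be deduced from the following statement.

\begin{prop}\label{key}
Let $\T$ be restricted and let $\T'$ be a simple quotient of $\T\star\Delta_\lambda$. Then $\mu(\T')=\mu(\T)+\lambda$.
\end{prop}

We recall from \cite[Sect.~3]{MV} that $S_\eta\cap\Gr^\kappa$ is empty or of pure dimension $\langle\rho,\kappa+\eta\rangle$, and that $S_\mu\cap\ol{\Gr^\mu}=N(\hO)\cdot t^\mu$ for $\mu\in\Lambda^+$. The first lemma is proved in the Appendix.

\begin{lem}\label{mv}
Let $Y$ be an irreducible component of $S_\eta\cap\Gr^\kappa$ with $\dim Y>0$. Then the closure of $Y$ contains a point $u_i(f)\cdot t^\eta\neq t^\eta$, for some $i$ and some $f\in\hK$.
\end{lem}

\sssec{}

The second lemma says that invariance under a single extra element is enough to make a sheaf descend.

\begin{lem}\label{descent}
Let $\T$ be simple, with $\mu(\T)=\mu$. Suppose that $\wt\T$ is isomorphic to its right translate by $u_i(f)$, where $f\in\hO$ has valuation less than $\langle\alpha_i,\mu\rangle$. Then $\T$ is not restricted.
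\end{lem}

\begin{proof}
The hypothesis implies that $\kappa=\mu-\omega_i$ is dominant. It is enough to show that $\wt\T$ is right $K_\kappa$--equivariant. Indeed, it then comes from a simple sheaf $\F_1$ on $\Gr^\kappa$, and (P1) gives $\T\simeq(j_{\kappa!*}\F_1)^{\omega_i}$.

Let $\Gamma\subset K(k)$ be the group of elements whose right translations preserve the isomorphism class of $\wt\T$. It contains $K_\mu$, and in particular $T(\hO)$. Since $G$ is adjoint, every root $\alpha$ admits a coweight $\gamma$ with $\langle\alpha,\gamma\rangle=1$. The units generate $\hO$ additively, so conjugation by $T(\hO)$ shows that $u_\alpha(h)\in\Gamma$ implies $u_\alpha(h\hO)\subset\Gamma$. Therefore $t^{-\kappa}\Gamma t^\kappa$ contains $u_j(\hO)$ for all $j$, including $j=i$. Hence it contains $N(k)$, which is generated by the simple root subgroups. By the same remark it then contains $u_\alpha(\hO)$ for all $\alpha>0$. Thus
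$$u_\alpha(t^n)\in\Gamma\quad\text{for }\alpha>0,\ n\geq\langle\alpha,\kappa\rangle .$$

Let $S$ be a smooth connected variety. Call a map $\phi:S\to K$ {\it good} if the pull-backs of $\wt\T$ to $K\times S$ under $(g,s)\mapsto g\phi(s)$ and under the projection are isomorphic. Pointwise products of good maps are good, and so are their conjugates by elements of $\Gamma$. By (P1) and (P2), a map which is good on a dense open subset of $S$ is good. Finally, the inclusion of a connected subgroup is good if and only if $\wt\T$ is equivariant for this subgroup.

Take $\alpha,n,\gamma$ as above and put $u=u_\alpha(t^n)$. The map $\gamma:\Gm\to T\subset K_\mu$ is good. Hence so is
$$z\mapsto\gamma(z)\cdot u\gamma(z)^{-1}u^{-1}=u_\alpha((z-1)t^n),\qquad z\in\Gm .$$
It follows that $s\mapsto u_\alpha(st^n)$ is good on all of ${\mathbb A}^1$. Modulo a congruence subgroup, $t^\kappa N(\hO)t^{-\kappa}$ is, as a variety, the direct product of finitely many such lines. So its inclusion is good. The inclusion of $B^-(\hO)$ is good as well, and by \eqref{cell} so is that of $K_\kappa$.
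\end{proof}

\ssec{Proof of Proposition \ref{key}}

\sssec{}

Write $\T=j_{\mu!*}\F$ and $\T'=j_{\nu!*}\F'$. By exactness of convolution, the complex $j_{\mu!}\F\star j_{\lambda!}\EE[d_\lambda]$ lies in perverse degrees $\leq0$, and its ${}^pH^0$ surjects onto $\T\star\Delta_\lambda$. Since $\T'$ embeds in ${}^pH^0(j_{\nu*}\F')$, we obtain
\begin{equation}\label{nonzero}
\Hom\big(j_\nu^*(j_{\mu!}\F\star j_{\lambda!}\EE[d_\lambda]),\F'\big)\neq0 .
\end{equation}

The variety of pairs in $\Gr^\mu\times\Gr^\nu$ in relative position $\lambda$ is $K\overset{K_\nu}\times X$, where
$$X=\Gr^\mu\cap\;t^\nu\cdot\Gr^{\lambda^*}.$$
Let $p_1,p_2$ be its projections to $\Gr^\mu$ and $\Gr^\nu$. By base change, the first argument in \eqref{nonzero} is $p_{2!}p_1^*\F[d_\lambda]$. Stratify $X$ by smooth irreducible $K_\nu$--stable subvarieties. For some stratum $X_0$, the restrictions of $p_1,p_2$ to $C=K\overset{K_\nu}\times X_0$ then satisfy
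$$\Hom_C(p_1^*\F[d_\lambda],\,p_2^!\F')\neq0 .$$

The variety $C$ is smooth and connected. The maps $p_1,p_2$ are $K$--equivariant, and their targets are homogeneous spaces with smooth connected stabilizers. So both maps are smooth and surjective with connected fibers. If $c=\dim X_0$, their relative dimensions are $c+d_\nu-d_\mu$ and $c$. We conclude that $p_1^\dagger\F$ and $p_2^\dagger\F'$ are simple, and that
\begin{equation}\label{shift}
\Hom_C\big(p_1^\dagger\F,\;p_2^\dagger\F'[2c-d_\mu-d_\lambda+d_\nu]\big)\neq0 .
\end{equation}
In particular, $c\geq\langle\rho,\mu+\lambda-\nu\rangle$.

\sssec{}

Let $P\supset B^-$ be the image of $K_\mu$ in $G$. The subset $N(\hO)\cdot t^\mu\subset\Gr^\mu$ is the preimage of the open $N$--orbit in $G/P$. This open orbit contains the base point, which lies in the closure of every $B^-$--orbit. So it meets every $B^-$--orbit. As $X_0$ is stable under $B^-\subset K_\nu$, the open subset $X_1=X_0\cap N(\hO)\cdot t^\mu$ is dense in $X_0$. But
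$$t^{-\nu}\cdot X_1\subset S_{\mu-\nu}\cap\Gr^{\lambda^*},$$
and the right--hand side has dimension $\langle\rho,\mu+\lambda-\nu\rangle$. Hence $c=\langle\rho,\mu+\lambda-\nu\rangle$, and $t^{-\nu}\cdot X_1$ is dense in an irreducible component of the right--hand side. The shift in \eqref{shift} is therefore zero, and
\begin{equation}\label{iso}
p_1^\dagger\F\simeq p_2^\dagger\F'.
\end{equation}

\sssec{}

For $x\in\Gr^\mu$ let $a_x:K\to\Gr^\mu$ be the map $g\mapsto gx$. Let $\ol X_0$ be the closure of $X_0$ in $\Gr^\mu$. We claim that
\begin{equation}\label{const}
a_x^\dagger\F\simeq\wt{\T'}\quad\text{for every }x\in\ol X_0 .
\end{equation}
Choose a smooth connected curve $D$ and a map $\phi:D\to\ol X_0$ whose image contains $x$ and meets $X_0$. The map $K\times D\to\Gr^\mu$, $(g,s)\mapsto g\phi(s)$, factors through $\Gr^\mu\times D$ as a composition of two smooth surjections with connected fibers. So the $\dagger$--pull-back of $\F$ to $K\times D$ is simple. By \eqref{iso} it agrees with $\wt{\T'}\boxtimes\EE[1]$ over $K\times\phi^{-1}(X_0)$. By (P2) the two agree everywhere. Restriction to a point of $D$ lying over $x$ gives \eqref{const}.

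\sssec{}

Suppose that $\nu\neq\mu+\lambda$. Since $X$ is non--empty, we have $\nu\leq\mu+\lambda$, and so $c>0$. By Lemma \ref{mv}, the closure of $X_1$ in $\Gr$ contains a point $x=u_i(f)\cdot t^\mu\neq t^\mu$. This point lies in $S_\mu\cap\ol{\Gr^\mu}=N(\hO)\cdot t^\mu$. Hence $x\in\ol X_0$ and $f\in\hO$. As $x\neq t^\mu$, the valuation of $f$ is less than $\langle\alpha_i,\mu\rangle$.

Since $\ol X_0$ is $T$--stable, it contains $t^\mu$ as well. So \eqref{const} gives $a_x^\dagger\F\simeq a_{t^\mu}^\dagger\F=\wt\T$. The left--hand side is the right translate of $\wt\T$ by $u_i(f)$. By Lemma \ref{descent}, $\T$ is not restricted, which is a contradiction. \qed

\ssec{Proof of Theorem \ref{st}}

\sssec{}

Let $\T=j_{\mu!*}\F$ be restricted. The sheaves $\T\star\Delta_\lambda$ and $\T\star\IC_\lambda$ are supported on $\ol{\Gr^{\mu+\lambda}}$. The part of the convolution diagram lying over the open orbit is the $K$--orbit of $(t^\mu,t^{\mu+\lambda})$, and it projects isomorphically onto $\Gr^{\mu+\lambda}$. So both sheaves restrict to $q^\dagger\F$ on $\Gr^{\mu+\lambda}$. By Proposition \ref{key},
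\begin{equation}\label{top}
\text{every simple quotient of }\T\star\Delta_\lambda\text{ is isomorphic to }\T^\lambda .
\end{equation}
In particular, $\T\star\IC_\lambda$ has no non--zero quotient supported on the boundary. The Verdier dual $\DD\T$ is also restricted, and $\DD(\T\star\IC_\lambda)\simeq\DD\T\star\IC_\lambda$. So there is no non--zero subobject supported on the boundary either. This proves (a).

\sssec{}

In (b) we may assume by rigidity that $V'=\EE$. Both sides are then left exact contravariant functors of $V$. The map between them is injective, because $\dim\Hom(\T,\T')\leq1$ and $V\mapsto\T\star V$ is exact and faithful.

By \eqref{top}, $\Hom(\T\star\Delta_\lambda,\T')=0$ for $\lambda\neq0$, since $\T'$ is restricted. Suppose that $V$ has a filtration by Weyl modules in which the trivial module occurs $m$ times. Then the right--hand side has dimension at most $m\cdot\dim\Hom(\T,\T')$. On the other hand $\dim\Hom_\cG(V,\EE)=m$, by \cite[II.4.13]{Ja}. So (b) holds for such $V$.

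Every finite--dimensional module is a quotient of a finite--dimensional module with a Weyl filtration. Indeed, its dual embeds in a sum of copies of $R$, which has a good filtration \cite[II.4.20]{Ja}. Now (b) follows by left exactness.

\sssec{}

By induction on $d_\mu$, every simple sheaf has the form $\T^\lambda$ with $\T$ restricted. Together with (a) this gives the existence in (c). The uniqueness follows from (b).

Let us prove (d). If $\wt\T_1\simeq\wt\T_2$, then $\T_1^{\mu(\T_2)}\simeq\T_2^{\mu(\T_1)}$ by (P1). If both $\T_1$ and $\T_2$ are restricted, (c) gives $\T_1\simeq\T_2$. Conversely, consider a simple perverse sheaf on $G(\hO/t^n)/B^-(\hO/t^n)$. If $\langle\alpha_i,\mu\rangle\geq n$ for all $i$, then $K_\mu$ maps into $B^-(\hO/t^n)$ by \eqref{cell}. So our sheaf pulls back to a simple sheaf $\F$ on $\Gr^\mu$. Writing $j_{\mu!*}\F=\T^\lambda$ with $\T$ restricted, we see that our sheaf is $\wt\T$. \qed

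\ssec{Proofs of Theorem \ref{hecke} and Corollary \ref{km}}

\sssec{}

The functor $\X\mapsto\X\star R$ is exact and left adjoint to the forgetful functor. Moreover, $(\X\star V)\star R$ is a sum of $\dim V$ copies of $\X\star R$. A non--zero eigensheaf $\F$ contains a simple perverse subsheaf. By Theorem \ref{st}(c), it therefore receives a non--zero map from $\T_1\star R$ for some restricted $\T_1$. For restricted $\T$, Theorem \ref{st}(b) gives
$$\Hom_{\Hecke(\Gr)}(\T_1\star R,\T\star R)=\Hom(\T_1,\T)\otimes R^\cG=\Hom(\T_1,\T).$$
So if $\F\subset\T\star R$, the composition $\T_1\star R\to\F\to\T\star R$ is an isomorphism. Hence $\T\star R$ is simple. The same two observations show that these objects are pairwise non--isomorphic and that there are no other simple objects. Finally, a composition series of $\X\in\Pv(\Gr)$ shows that $\X\star R$ has finite length. \qed

\sssec{}

Raskin and Yang \cite{RY} proved the conjecture of \cite{FG} that global sections induce a t--exact equivalence between Hecke eigen--D--modules over $\on{Spec}({\mathfrak z})$ and $\widehat{\mathfrak g}_{crit}$--modules with regular central character. Pass to the hearts, and then to the objects killed by $\ker\chi$. Trivializing the $\cG$--torsor at $\chi$, we get an equivalence between $R$--modules in all D--modules on $\Gr$ and smooth $\widehat{\mathfrak g}_{crit}$--modules with central character $\chi$. It takes $\X\star R$ to $\Gamma_\chi(\X)$. Submodules of ind--holonomic D--modules are ind--holonomic, so the corollary follows from Theorem \ref{hecke}. \qed

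\section{Construction}

From now on $k=\ol{\mathbb F}_q$ and $\EE=\Ql$. In this section we construct the orbit $\bO(\T)$ and an action of $\Rep(\cG_e)$ on $\Pv_\bO$.

\ssec{Spectral supports}

\sssec{}\label{deeq}

We recall the formalism of de--equivariantization (cf. \cite{AG}, \cite[Sect.~2.2]{B3}). Let $L$ be a linear algebraic group, and let $\Rep(L)$ act exactly on an abelian category ${\mathcal C}$ of finite length. Then $L$ acts on the category of $\OO(L)$--modules in the ind--completion of ${\mathcal C}$. The functor $\X\mapsto\X\star\OO(L)$ identifies this ind--completion with the category of $L$--equivariant $\OO(L)$--modules, and it takes $\X\star U$ to $(\X\star\OO(L))\otimes U$. In particular,
\begin{equation}\label{inv}
\Hom(\X,\X'\star U)=\big(\Hom(\X,\X'\star\OO(L))\otimes U\big)^L,\qquad U\in\Rep(L).
\end{equation}

\sssec{}\label{coh}

Let $\Coh_{fr}\subset\Coh^\cG(\cg)$ be the full subcategory of modules $V\otimes\OO(\cg)$. By \cite[Proposition 4]{AB}, $Z$ extends to a monoidal functor on $\Coh_{fr}$ which takes the tautological endomorphism of $V\otimes\OO(\cg)$ to $M_V$. This defines the action of $\OO(\cg)$ on $\X\star R$ used in Sect.~\ref{defsupp}. The ideal $J(\X)$ is $\cG$--stable. A finite--dimensional $\cG$--submodule $V\subset\OO(\cg)$ lies in it if and only if the corresponding map $\X\star V\to\X$ is zero.

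The objects of $\Coh_{fr}$ are projective generators of $\Coh^\cG(\cg)$. So their action on $\Pv(\Fl)$ extends to a right exact action of $\Coh^\cG(\cg)$, and
\begin{equation}\label{tensor}
(\X\star\E)\star R\simeq(\X\star R)\underset{\OO(\cg)}\otimes\E,\qquad\E\in\Coh^\cG(\cg).
\end{equation}
The functor $\X\mapsto\X\star R$ is exact and faithful. Hence the spectral support of $\X$ is the union of those of its constituents. It lies in the nilpotent cone, because every $M_V$ is nilpotent.

\ssec{Proof of Theorem \ref{fl}(a)}

\sssec{}

Let $J$ be a $\cG$--stable ideal not contained in $J(\T)$. Then $J\cdot(\T\star R)$ is a non--zero equivariant submodule of $\T\star R$. Since $\T$ is simple, it is all of $\T\star R$. So a product of such ideals is not contained in $J(\T)$ either. The minimal primes over $J(\T)$ are $\cG$--stable, as $\cG$ is connected, and some product of their powers lies in $J(\T)$. Hence $J(\T)$ is prime. There are finitely many nilpotent orbits, so $J(\T)$ is the ideal of an orbit closure.

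\sssec{}

We have ${}^pH^n(\T\star\IC_w)\star V={}^pH^n(\T\star(\IC_w\star V))$, compatibly with morphisms in $\Coh_{fr}$. So if $\T$ is a constituent of ${}^pH^n(\T\star\IC_w)$, then $J(\IC_w)\subset J(\T)$.

It remains to find one such $w$ for which the opposite inclusion holds. Let $V\subset J(\T)$ be a finite--dimensional $\cG$--submodule generating this ideal. Applying $Z$ to the Koszul complex $\bigwedge^\bullet V\otimes\OO(\cg)$, we get a finite complex ${\mathcal K}^\bullet$ in $\Pv_{\Iw}(\Fl)$, which we regard as an object of the equivariant derived category. Elements of $V$ act on ${\mathcal K}^\bullet\star R$ by null--homotopic maps. So every constituent $\IC_w$ of the cohomology of ${\mathcal K}^\bullet$ satisfies $J(\IC_w)\supset J(\T)$. On the other hand, $\T\star{\mathcal K}^\bullet$ is a complex of perverse sheaves with zero differential, whence ${}^pH^0(\T\star{\mathcal K}^\bullet)=\T$. Therefore $\T$ occurs in the perverse cohomology of $\T\star\IC_w$ for one of these $w$. \qed

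\ssec{The action of the centralizer}

Fix a nilpotent orbit $\bO$ and a point $e\in\bO$, and put $L=\cG_e$.

\begin{prop}\label{action}
There is an action of $\Rep(L)$ on $\Pv_\bO$, exact in both variables, whose restriction to $\Rep(\cG)$ is convolution with central sheaves. A morphism in $\Coh_{fr}$ acts through its fiber at $e$. In particular, $M_V$ acts as $e\in\End_L(V)$.
\end{prop}

\begin{proof}
By Sect.~\ref{coh}, $\Coh^\cG(\ol\bO)$ acts on $\Pv_{\leq\bO}$. Let $f$ run over the functions on $\ol\bO$ which vanish on $\ol\bO\setminus\bO$. The functors $\X\mapsto(\X\star R)[f^{-1}]$ are exact. Their common kernel is $\Pv_{<\bO}$. Indeed, $\X\star R$ is generated by the finite length object $\X$, so its localization vanishes only if it is killed by a power of $f$.

Any $\E\in\Coh^\cG(\ol\bO)$ is locally free on $\bO$. So $\E[f^{-1}]$ is a projective $\OO(\ol\bO)[f^{-1}]$--module, and short exact sequences in $\Coh^\cG(\ol\bO)$ split after inverting $f$. By \eqref{tensor}, the bifunctor $(\X,\E)\mapsto\X\star\E$, regarded with values in $\Pv_\bO$, is exact in each variable. It vanishes if either argument is supported on $\ol\bO\setminus\bO$. Hence it descends to an action on $\Pv_\bO$ of the Serre quotient $\Coh^\cG(\bO)$ of $\Coh^\cG(\ol\bO)$. Taking the fiber at $e$ identifies this quotient with $\Rep(L)$.
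\end{proof}

\section{Proofs-II}

\ssec{A finiteness theorem}

\sssec{}

The following proposition is responsible for the finiteness of the index in Theorem \ref{fl}. It is an analog of the finiteness of a Hecke algebra over its center.

\begin{prop}\label{finite}
For any $\X,\X'\in\Pv(\Fl)$, the $\OO(\cg)$--module $\Hom(\X,\X'\star R)$ is finitely generated.
\end{prop}

\begin{proof}
Let $h$ be a linear functor from $\Pv_{\Iw}(\Fl)$ to vector spaces. Then
$$h(Z(R))=\bigoplus_V h(Z(V))\otimes V^*,$$
where $V$ runs over the irreducible representations, is an $\OO(\cg)$--module depending exactly on $h$. Call $h$ {\it finite} if this module is finitely generated. Finite functors are stable under subquotients and extensions. We must show that $\cS\mapsto\Hom(\X,\X'\star\cS)$ is finite.

\smallskip

\noindent{\bf Step 1.} Let $i_w$ be the embedding of the point $w\in\Fl$. We claim that each functor $\cS\mapsto H^b(i_w^!\cS)$ is finite. It can be written as $\Hom(j_{w!}\Ql,\cS[b'])$ for some $b'$. Here $j_w$ is the embedding of the $\Iw$--orbit of $w$, and $\Hom$ is taken in the derived category of sheaves equivariant for the pro--unipotent radical of $\Iw$.

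By \cite[Theorem 1]{B3}, there is an equivalence $\Phi$ from this category to $\on{D}^b\Coh^\cG(St')$, where $St'$ is the fiber product over $\cg$ of the Grothendieck and Springer resolutions. By its construction (\cite[Sects.~2.2 and 4]{B3}), $\Phi$ commutes with the action of $\Coh_{fr}$. So our module is the non--equivariant Ext group
$$\on{Ext}^{b'}_{St'}\big(\Phi(j_{w!}\Ql),\Phi(\delta_1)\big).$$
It is finitely generated, because $St'$ is proper over $\cg$.

\smallskip

\noindent{\bf Step 2.} Identify the convolution diagram with $\Fl\times\Fl$ by its two projections. By duality and the projection formula,
$$\Hom(\X,\X'\star\cS)^*\simeq H^0_c\big(\Fl\times\Fl,\;(\DD\X'\boxtimes\X)\otimes(\Ql\,\wt\boxtimes\,\DD\cS)\big).$$
The support of $\DD\X'\boxtimes\X$ is of finite type and does not depend on $\cS$. Relative position cuts it into finitely many locally closed pieces $Y_w$. The stabilizers of $\Iw$ on $\Fl$ are connected. So on $Y_w$ the $b$--th cohomology sheaf of $\Ql\,\wt\boxtimes\,\DD\cS$ is constant with fiber $H^{-b}(i_w^!\cS)^*$, functorially in $\cS$. Hence our functor has a finite filtration whose graded pieces are subquotients of the functors
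$$\cS\mapsto H^a_c(Y_w,\DD\X'\boxtimes\X)^*\otimes H^a(i_w^!\cS).$$
The first factor is finite--dimensional, and is non--zero for only finitely many pairs $(w,a)$. So we conclude by Step 1.
\end{proof}

\sssec{}

For the rest of this section $\T$ is as in Theorem \ref{fl}, $\bO=\bO(\T)$, and $e$ and $L$ are as in Proposition \ref{action}. Note that $\T$ is a simple object of $\Pv_\bO$. Put
$$A=\Hom_{\Pv_\bO}(\T,\T\star\OO(L)).$$

\begin{lem}\label{findim}
The space $A$ is finite--dimensional, and $A^L=\Ql$.
\end{lem}

\begin{proof}
If $\X\in\Pv_{<\bO}$, then $\X\star V^*\in\Pv_{<\bO}$, and so $\Hom(\X,\T\star V)=\Hom(\X\star V^*,\T)=0$. Thus $\T\star V$ has no non--zero subobject in $\Pv_{<\bO}$, while $\T$ has no non--zero quotient there. Hence $\Hom(\T,\T\star V)$ is the same in $\Pv(\Fl)$ and in $\Pv_\bO$. Applying \eqref{inv} to $\cG$ and to $L$, we get
$$\big(\Hom(\T,\T\star R)\otimes V\big)^\cG\simeq(A\otimes V)^L,$$
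compatibly with morphisms in $\Coh_{fr}$. For trivial $V$ this gives $A^L=\Ql$. In general it says that $\Hom(\T,\T\star R)$ is the $\OO(\cg)$--module of global sections of the equivariant quasi--coherent sheaf on $\bO$ with fiber $A$. Since $\bO$ is open in the affine variety $\ol\bO$, the fiber of this module at $e$ is $A$. Now apply Proposition \ref{finite}.
\end{proof}

\ssec{Semisimplicity}

\begin{lem}\label{gabber}
If $U\in\Rep(L)$ is irreducible, then $\T\star U$ is semisimple in $\Pv_\bO$.
\end{lem}

\begin{proof}
After a twist, $\T$ is pure, by \cite[Proposition VII.7]{La} and \cite{De}. By \cite[Proposition 6(b)]{Ga}, $\T\star Z(V)$ is the sheaf of nearby cycles of the external product of $\T$ with the global version of $\cS_V$, which is also pure. The isomorphism respects the monodromy; see the proof of \cite[Proposition 7]{Ga}. By Gabber's theorem \cite[Sect.~5.1]{BB}, the graded pieces of the monodromy filtration of $\T\star Z(V)$ are pure. Hence they are semisimple over $k$, by \cite[5.3.8]{BBD}.

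Let $\on{gr}V$ be the associated graded of $V$ for the monodromy filtration of $e$, which is a filtration by $L$--submodules. Exact functors preserve monodromy filtrations. So Proposition \ref{action} shows that $\T\star\on{gr}V$ is semisimple in $\Pv_\bO$. Since $\OO(L)$ is a quotient of $\OO(\cG)$, the module $U$ is a constituent of some $V|_L$, and hence of $\on{gr}V$. So $\T\star U$ is a subquotient of a semisimple object.
\end{proof}

\ssec{Proof of Theorem \ref{fl}(b)}

\sssec{}

We apply Sect.~\ref{deeq} to $L$ and $\Pv_\bO$. Let $\F=\T\star\OO(L)$. Then $A$ is the endomorphism algebra of the $\OO(L)$--module $\F$, and $L$ acts on it by algebra automorphisms.

The radical ${\mathfrak r}$ of $A$ is $L$--stable, so ${\mathfrak r}\cdot\F$ is an equivariant submodule of $\F$. It is proper, because ${\mathfrak r}$ is nilpotent by Lemma \ref{findim}. Since $\T$ is simple, it is zero. So $A$ is semisimple, that is, a product of matrix algebras.

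Since $A^L=\Ql$, the group $L$ permutes the factors transitively. Let $\End(\tau)$ be one of them and let $H\subset L$ be its stabilizer. Then $H$ has finite index and $\tau$ is a projective representation of $H$. The pair $(H,\tau)$ is canonical up to conjugation. Let ${\mathcal M}$ be the category of finite--dimensional $L$--equivariant right $A$--modules. The functor $Q\mapsto Q\otimes_A\tau$ is an equivalence ${\mathcal M}\simeq\Rep_\tau(H)$. It commutes with the action of $\Rep(L)$ and takes $A$ to $\tau$.

\sssec{}

For $Q\in{\mathcal M}$, let $\Theta(Q)$ be the object corresponding to the equivariant $\OO(L)$--module $Q\otimes_A\F$. The functor $\Theta$ commutes with the action of $\Rep(L)$, and $\Theta(U\otimes A)=\T\star U$. It is exact, because $A$ is semisimple. Every $Q$ is a quotient of some $U\otimes A$, and every $U$ is a subquotient of some $V|_L$. So $\Theta$ takes values in $\langle\T\rangle$.

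Every $A$--module is a summand of a free one. Therefore
$$\Hom_{\OO(L)}(Q\otimes_A\F,\,Q'\otimes_A\F)=\Hom_A(Q,Q').$$
Taking $L$--invariants, we see that $\Theta$ is fully faithful. Since $\Theta(A)=\T$ is simple, $A$ is a simple object of ${\mathcal M}$. In other words, $\tau$ is irreducible.

Let $Q\in{\mathcal M}$ be simple and let $U\subset Q$ be an irreducible $L$--submodule. Then $U\otimes A\to Q$ is surjective, so $\Theta(Q)$ is a quotient of $\T\star U$. By Lemma \ref{gabber} it is semisimple. Its endomorphisms are scalars, so it is simple.

Thus $\Theta$ is exact and fully faithful, and it preserves simple objects. A simple subobject of any $\Theta(Q)$ is then isomorphic to the image of a constituent of $Q$, and hence comes from a subobject of $Q$. By induction on the length, the essential image of $\Theta$ is stable under subquotients. It contains all the objects $\T\star Z(V)$, so it equals $\langle\T\rangle$. The assertions about $Z(V)$ and $M_V$ follow from Proposition \ref{action}. \qed

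\section{Appendix}

Here we prove Lemma \ref{mv}. The statement is geometric, so we may use $\Ql$--sheaves. Let $V$ be the irreducible representation of $\cG$ with highest weight $\kappa$.

\medskip

\noindent{\bf A.1.}
By \cite[Sect.~3]{MV}, the weight space $V(\eta)$ is $H_c^{d_\eta}(S_\eta,\IC_\kappa)$, and it coincides with the top compactly supported cohomology of $S_\eta\cap\Gr^\kappa$. Let $\ol Y$ be the closure of $Y$ in $S_\eta$. On a smaller orbit $\Gr^{\kappa'}$ the sheaf $\IC_\kappa=\Delta_\kappa$ lives in degrees $\leq-d_{\kappa'}-2$, and $\dim(\ol Y\cap\Gr^{\kappa'})\leq\langle\rho,\kappa'+\eta\rangle$. So $H_c^{d_\eta}(\ol Y,\IC_\kappa)$ is the top compactly supported cohomology of $Y$. Restriction to $\ol Y$ is therefore a non--zero linear form
$$\varphi:V(\eta)\to H_c^{d_\eta}(\ol Y,\IC_\kappa)\simeq\Ql .$$

\noindent{\bf A.2.}
Let $G_i\subset G$ be the Levi subgroup with roots $\pm\alpha_i$. Let $r_i:S_\eta\to u_i(\hK)\cdot t^\eta$ be the projection. It is the contraction by the coweight $\sum_{j\neq i}\omega_j$. Since $\ol Y$ is closed and $T$--stable, we have $r_i(\ol Y)\subset\ol Y$. Suppose that the conclusion of the lemma fails. Then $\ol Y\subset r_i^{-1}(t^\eta)$ for every $i$.

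We now use the compatibility of the Satake equivalence with restriction to Levi subgroups (see \cite{BG,BR}). It says that $r_{i!}(\IC_\kappa|_{S_\eta})[\langle2\rho-\alpha_i,\eta\rangle]$ is the restriction to $u_i(\hK)\cdot t^\eta$ of the spherical sheaf on $\Gr_{G_i}$ attached to $V|_{\cG_i}$, compatibly with weight spaces. So $\varphi$ factors through the stalk of this sheaf at $t^\eta$ in degree $n=\langle\alpha_i,\eta\rangle$.

The $G_i(\hO)$--orbit of $t^\eta$ has dimension $|n|$. Hence the stalk at $t^\eta$ of a simple summand lives in degrees $\leq-|n|$, and in degrees $<-|n|$ unless $\eta$ is an extremal weight of the summand. So only the summands with lowest weight $\eta$ contribute in degree $n$. This means that $\varphi$ vanishes on $V(\eta)\cap e_iV$, where $e_i\in\cg$ is the Chevalley generator.

This holds for every $i$. But the subspaces $e_iV$ span all weight spaces of $V$ except the lowest one. Since $\varphi\neq0$, we get $\eta=w_0\kappa$. Then $\dim Y=0$, contrary to the assumption. \qed

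\end{document}
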